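\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{propo}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\I}{\mathbb I}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\sL}{\mathscr L}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\Nm}{\mathrm N}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}

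\begin{document}

\title{Stark--Heegner points over cubic fields and exceptional zeros}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E/\Q$ be an elliptic curve with split multiplicative reduction at a prime $p$ which is inert in a real quadratic field $K$. We study Darmon's Stark--Heegner point $P_\chi$ for a ring class character $\chi$ of $K$ of order three or six, so that the predicted field of definition is not abelian over $\Q$. Under the conditions in which the point attached to $\chi^3$ is known to have infinite order, we prove that $P_\chi\ne0$ if and only if $L'(E/K,\chi,1)\neq0$, and that $P_\chi$ is an algebraic multiple of a global point. If one auxiliary quadratic twist has non-zero central value, then $P_\chi$ is itself a global point. The proof uses an exceptional zero formula, valid for characters of every order, which sees the whole Stark--Heegner point rather than its trace to $\Q_p$. We deduce new cases, up to algebraic factors, of Rivero's variant of the elliptic Stark conjecture.
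\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The elliptic Stark conjecture of Darmon, Lauder and Rotger \cite{DLR} expresses a value of a triple product $p$-adic $L$-function through logarithms of global points on an elliptic curve. At a prime of split multiplicative reduction, Rivero \cite[Conjecture 1.2]{Ri} proposed a companion formula for a second derivative at an exceptional zero. Suppose that the two weight one forms are theta series of a real quadratic field in which $p$ is inert. This derivative is then a product of logarithms of two of the Stark--Heegner points of Darmon \cite{Da}. These points are defined by $p$-adic integration, and the problem is to show that they are global.

For a quadratic ring class character, and under a sign condition, this is a theorem of Bertolini and Darmon \cite{BD2}, extended by Mok \cite{Mo2} and by Longo, Martin and Hu \cite{LMH}. Their proofs use the fact that the field cut out by the character is biquadratic, so that it carries classical Heegner points. For the other characters, Darmon--Rotger \cite{DR} and Bertolini--Seveso--Venerucci \cite{BSV} show, under a non-vanishing hypothesis, that the trace of the point to $\Q_p$ comes from a Selmer class. This yields neither a global point nor a relation with the complex $L$-function.

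Here we treat characters of order three and six. The global points come from Shimura curves over a non-Galois totally real cubic field.

\vskip 12pt

{\bf Setting and notations.} Let $E/\Q$ have conductor $N=pN_0$ and split multiplicative reduction at $p\geq5$, with Tate period $q_E$. As in \cite{BD2}, we assume that some prime $q_0$ divides $N_0$ exactly. Let $K$ be a real quadratic field, with quadratic character $\chi_K$, in which $p$ is inert and every prime factor of $N_0$ splits. We write $z\mapsto\bar z$ for the conjugation of $K_p$.

Let $\log$ be the branch of the $p$-adic logarithm with $\log q_E=0$. It identifies $E(K_p)\otimes\Q$ with the $\Q_p$-vector space $K_p$. Put
\[ \log^{\pm}z=\log z\pm\log\bar z. \]

Let $\chi$ be a narrow ring class character of $K$ of conductor prime to $N$. It cuts out a field $H_\chi$, which we embed in $K_p$. The function $L(E/K,\chi,s)$ has root number $-1$. Darmon's construction, recalled in Section \ref{sec-SH}, gives a point
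\[ P_\chi\in E(K_p)\otimes\Q(\chi). \]
He conjectured that it lies in $E(H_\chi)\otimes\Q(\chi)$, and that it is non-zero exactly when $L'(E/K,\chi,1)\neq0$.

We regard Dirichlet characters as characters of any number field through the norm. If $\chi$ has order three or six, then $\chi=\chi_3\psi$, where $\chi_3$ is cubic and $\psi$ is a Dirichlet character with $\psi^2=1$. We normalize $\psi$ by $\psi(p)=-1$ and put $\psi'=\psi\chi_K$. Let $H$ be the $S_3$-extension of $\Q$ cut out by $\chi_3$, and let $F_3$ be its cubic subfield $H\cap\Q_p$. Both fields are totally real. Consider the following hypotheses.
\begin{enumerate}
\item[(H1)] $L(E,\psi,1)\neq0$ and $L'(E,\psi',1)\neq0$.
\item[(H2)] There is a quadratic Dirichlet character $\omega_0$, ramified at $p$ and with the same local components as $\psi$ at the places dividing $N_0\infty$, such that $L(E/F_3,\omega_0,1)\neq0$.
\end{enumerate}
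Hypothesis (H1) is the condition under which the results quoted above produce a point of infinite order for the character $\chi^3$. It does not involve $\chi_3$. For cubic $\chi$ it says that $E$ has analytic rank one and its twist by $K$ has analytic rank zero. All the twists allowed in (H2) have root number $+1$, so (H2) is expected to hold always. It can be certified by a finite computation with modular symbols (Remark \ref{rem-H2}).

\vskip 6pt

{\bf (i) Algebraicity of Stark--Heegner points.} The main result is the following.

\begin{theorem}\label{main}
Let $\chi$ have order three or six, and assume {\rm (H1)}.
\begin{enumerate}
\item[(a)] $P_\chi\neq0$ if and only if $L'(E/K,\chi,1)\neq0$.
\item[(b)] $P_\chi=\alpha\,\mathbf P$, where $\alpha\in\Q_p^\times$ is an algebraic number and $\mathbf P\in E(H_\chi)\otimes\Q(\chi)$ is an eigenvector of $\Gal(H_\chi/K)$ with character $\chi$ or $\chi^{-1}$.
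\item[(c)] If {\rm (H2)} also holds, then $\alpha$ may be taken in $\Q^\times$. Thus $P_\chi$ belongs to $E(H_\chi)\otimes\Q(\chi)$.
\end{enumerate}
\end{theorem}

For example, let $K$ have narrow class number three, and assume (H1) and (H2) for a cubic character of its class group. Together with \cite{BD2}, the theorem shows that each Stark--Heegner point attached to the maximal order has a positive multiple defined over the Hilbert class field of $K$.

The theorem falls short of Darmon's full conjecture for these characters in two ways. It needs the stated non-vanishing hypotheses, and it gives the reciprocity law only up to inverting $\chi$.

\vskip 6pt

{\bf (ii) An exceptional zero formula.} The Hida family of $E$ over $K$ with trivial central character has two weight variables. Its tangent space at $E$ is the plane of logarithms $\lambda=u\log^++v\log^-$ on $E(K_p)$. Let $\sL_K(\chi)$ be the function on this family which interpolates central values twisted by $\chi$ (Section \ref{sec-L}).

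\begin{theorem}\label{hessian}
Let $\chi$ be a ring class character of any order, of conductor prime to $N$. Then $\sL_K(\chi)$ vanishes to order at least two at $E$, and its quadratic term is
\[ \lambda\longmapsto c\cdot\lambda(P_\chi)\,\lambda(P_{\chi^{-1}}),\qquad c\in\bar\Q^\times. \]
\end{theorem}

On the line $v=0$ this is essentially the formula of \cite{BD2}, which sees only the trace of $P_\chi$ to $\Q_p$. To recover the other component we trade the second weight variable for an anticyclotomic twist. Since $K$ has no anticyclotomic $\Z_p$-extension, we use a sequence of characters ramified at auxiliary primes.

To prove Theorem \ref{main} we pass to the sextic field $H$, which has three primes above $p$. The leading term of its $p$-adic $L$-function is the square of a trilinear form on the plane of logarithms. This form is invariant under cyclic permutations, hence symmetric, hence determined by its restriction to the diagonal. Theorem \ref{hessian} computes that restriction in terms of Stark--Heegner points. In the directions coming from $F_3$, the same form is divisible by the logarithm of a Heegner point over $F_3$. Comparing the two descriptions identifies $P_\chi$.

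Several ingredients come from earlier work. The comparison of points by means of Hida families is the method of \cite{BD1}, \cite{BD2} and \cite{Mo1}. Improved $p$-adic $L$-functions are due to Greenberg and Stevens \cite{GS}. For Gross--Stark units, a similar norm ambiguity was removed with anti-parallel weights in \cite{DPV} and with auxiliary ramification in \cite{DK}. Our limiting argument is in the style of Taylor and Wiles. The trilinear form is closely related to the plectic points of Fornea and Gehrmann; see \cite{HM} for their relation with weight derivatives, and \cite{FG} for factorizations over polyquadratic fields.

\vskip 6pt

{\bf (iii) The triple product $p$-adic $L$-function.} In Section \ref{sec-app} we deduce cases of \cite[Conjecture 1.2]{Ri}, modulo $\bar\Q^\times$, in which the Artin representation is a sum of two irreducible representations induced from $K$.

\section{Preliminaries}

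We fix an isomorphism $\bar\Q_p\simeq\mathbb C$ and a sufficiently large finite extension $k$ of $K_p$, with ring of integers $\cO$. Let $w_\infty=\pm1$ be the sign of $\chi$ at the two real places of $K$. A Hecke character \emph{has sign} $w_\infty$ if it has this sign at every real place. We count the trivial character among the quadratic ones.

Throughout, $F$ is one of $\Q$, $K$, $F_3$, $H$, of degree $d$. It is unramified at the primes dividing $N$. By quadratic and cubic base change, $E/F$ corresponds to a cuspidal representation $\pi_F$ of $\mathrm{PGL}_2(\A_F)$. We write $F_p=F\otimes\Q_p$, with ring of integers $\cO_p$. Local $\epsilon$-factors are taken with respect to the standard additive character $\mathbf e$ and self-dual measures.

\subsection{Hida families}

We use the following standard facts from Hida theory. See \cite{Hi1} and \cite{Hi2}, and see \cite{GS}, \cite{BD1} and \cite{BDJ} for the formulation with measures and distributions.

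Consider the nearly ordinary Hecke algebra of $F$ with tame level $N_0$ and trivial central character. It is finite over $\cO[[1+p\cO_p]]$ and \'etale at the point $x_0$ attached to $\pi_F$. The localizations at $x_0$ of the ordinary cohomology groups used below are free of rank one, for each choice of signs at infinity.

Let $\I_F$ be the irreducible component through $x_0$, and let $R_F$ be its local ring at $x_0$, which is regular. We write $O(n)$ for an element of the $n$-th power of its maximal ideal. We write $\doteq$ for equality up to a unit of $R_F$ whose value at $x_0$ is algebraic.

The Hecke operators away from $N$ give elements $a_v\in\I_F$. Those at $p$ give a character $\delta:F_p^\times\to\I_F^\times$, trivial on roots of unity, with $\delta_{x_0}=1$. Let $I(\delta)$ be the module of continuous functions $\phi$ on $\prod_{\fp\mid p}(F_\fp^2\setminus0)$ with
\[ \phi(tz)=\delta(t)^2\phi(z),\qquad\text{with the action}\quad (g\phi)(z)=\delta(\det g)^{-1}\phi(zg). \]

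An \emph{arithmetic point} is a point $x$ of $\I_F$ at which $\delta$ has finite order on $\cO_p^\times$. We tacitly discard a closed subset not containing $x_0$. We also require the conductors of the $\delta_{x,\fp}$ to be large compared with those of the other characters under discussion. The remaining points are Zariski dense. Each of them gives a cuspidal representation $\pi_x$ of parallel weight two, with the same conductor and Atkin--Lehner signs away from $p$ as $\pi_F$. Its component at $p$ is the space of locally constant functions in $I(\delta_x)$. At $x_0$ the component at $\fp$ is instead the Steinberg representation, the quotient by the constants.

For $F\subset F'$, base change gives a map $\I_{F'}\to\I_F$, written $h\mapsto h|_F$. It sends $\delta$ to $\delta\circ\Nm_{F'/F}$.

Let $W_\fp\subset R_F$ be the ideal generated by the $\delta(t)-1$ with $t\in\cO_\fp^\times$. The various $W_\fp$ are generated by disjoint parts of a regular system of parameters. The next lemma is the argument of Greenberg and Stevens.

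\begin{lemma}\label{tangent}
The character $\delta_\fp$ is trivial modulo $W_\fp$. The map sending a tangent vector to the derivative $(\lambda_\fp)_\fp$ of $\delta$ identifies the tangent space of $R_F$ with $\bigoplus_{\fp\mid p}\Hom_{\rm cts}(E(F_\fp),k)$.
\end{lemma}

\begin{proof}
We may complete $R_F$. Let $\fm$ be its maximal ideal, and let $J$ be generated by the $\delta(t)-1$ with $t\in F_\fp^\times$. At $\fp$, the Galois representation of the family is an extension of $\delta$ by $\delta^{-1}(1)$. Its class in $H^1(F_\fp,\delta^{-2}(1))$ lifts the Kummer class of $q_E$. By local class field theory, the obstruction to lifting this class from $R_F/J$ to $R_F/\fm J$ is $\pm(\delta(q_E)^2-1)\in J/\fm J$. The obstruction vanishes, so $\delta(q_E)-1\in\fm J$.

As $q_E$ has non-zero valuation, $J$ is generated by $W_\fp$ and $\delta(q_E)-1$. Nakayama's lemma gives $J=W_\fp$. We also obtain $\lambda_\fp(q_E)=0$, and the second assertion follows from \'etaleness.
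\end{proof}

\subsection{Central p-adic L-functions}\label{sec-L}

Let $\rho$ be an Artin representation of $F$, unramified at $N_0$, whose conductor away from $p$ is $\mathfrak f(\rho)$. For an arithmetic point $x$ put
\[ \Lambda(x,\rho)=\Nm\mathfrak f(\rho)^{1/2}\prod_{\fp\mid p}\frac{\epsilon(0,\delta_{x,\fp}^{-1}\otimes\rho_\fp^\vee)}{\epsilon(\frac12,\rho_\fp^\vee)}\cdot L(\tfrac12,\pi_x\otimes\rho). \]
We use this only for sums of characters and of representations induced from quadratic extensions. It is multiplicative in $\rho$. Local $\epsilon$-factors are inductive in degree zero. Hence, for a character $\nu$ of one of our fields $F'\supset F$,
\begin{equation}\label{artin}
\Lambda(x,\Ind\nu)=\Nm(\mathrm{disc}_{F'/F})^{1/2}\,\Lambda(x_{F'},\nu),
\end{equation}
where $x_{F'}$ is the base change of $x$.

We recall how these numbers are interpolated. Let $\mathcal A\subset I(\delta)$ consist of the functions supported on the lines through $(1,z)$ with $z\in\cO_p$, regarded as functions of $z$. It is stable under the Iwahori subgroup. For integral $t$, the matrix $a(t)=\mathrm{diag}(t,1)$ acts on it by $a(t)\phi(z)=\delta(t)\phi(z/t)$.

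Hida theory provides an eigenclass $\Psi\in H^d_c(Y_0(N),\mathcal A^\vee)$ of sign $w_\infty$ on the Hilbert modular variety, where $\mathcal A^\vee$ is the module of $\I_F$-valued measures. We take its specialization at $x_0$ to be non-zero and rational. Let $x$ be arithmetic or equal to $x_0$. Up to a scalar depending only on $x$, the class $\Psi_x$ sends a locally constant $\phi$ to the cusp form which is new away from $p$ and whose component at $p$ is the image of $\phi$.

Let $\nu$ be a finite order Hecke character of sign $w_\infty$, possibly with values in a group ring. Assume that its conductor away from $p$ divides an ideal $\fm$ prime to $N$. Let $\phi\in\mathcal A$ satisfy $a(t)\phi=\nu(t)^{-1}\phi$ for $t\in\cO_p^\times$. We integrate $\nu(t)\Psi(\phi)$ over the modular symbol $t\mapsto a(t)g_\fm$. Here $t$ runs over the idele classes modulo the units congruent to $1$ modulo $\fm$, and $g_\fm$ is the usual unipotent matrix with denominator $\fm$. Call the result $Z_\fm(\phi,\nu)$.

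This construction also makes sense over any quotient of the coefficient ring. The fact that $\Psi$ is an eigenclass for $U_p$ means that
\begin{equation}\label{Up}
Z_\fm(a(p)\phi,\nu)=\nu_p(p)^{-1}Z_\fm(\phi,\nu).
\end{equation}
Put $\mathbf L_\fm(\nu)=Z_\fm(\delta\nu_p\cdot1_{\cO_p^\times},\nu)$. We omit $\fm$ when it is $\mathfrak f(\nu)$.

The value of $\mathbf L_\fm(\nu)$ at $x$ is a Hecke zeta integral. Apart from a constant depending only on $x$, and the value of $\nu$ at a fixed idele, its local factors are as follows.
\begin{itemize}
\item At $v\nmid p\fm$ it is the Euler factor $L_v$ of $L(\frac12,\pi_x\otimes\nu)$.
\item At $v\mid\fm$, if $\nu_v$ has conductor $\fm_v$, it is a Gauss sum of $\nu_v$.
\item At $v\,\|\,\fm$, if $\nu_v$ is unramified, it is $(\Nm v-1)L_v-\Nm v=\nu(v)\big(a_v-\nu(v)-\nu(v)^{-1}\big)L_v$.
\item At $\fp\mid p$, the Kirillov function of $\phi$ is $\delta(t)|t|\int\phi(z)\mathbf e(-tz)dz$. The factor is therefore the principal value $\int\delta\nu(t)\mathbf e(t)dt$. At an arithmetic point this is $\epsilon(0,\delta^{-1}\nu^{-1})$. At $x_0$ it vanishes exactly when $\nu_\fp=1$.
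\end{itemize}
Thus $\mathbf L(\nu)(x)=c_xc_\nu\Lambda(x,\nu)$ at arithmetic points, with $c_\nu\in\bar\Q^\times$. We remove the unknown period $c_x$ by dividing by a fixed twist.

\begin{lemma}\label{varrho}
There is a Dirichlet character $\varrho$ of sign $w_\infty$ and conductor prime to $N$ such that $\varrho(p)^2\ne1$ and $L(E/K,\varrho,1)\neq0$. In the setting of Theorem \ref{main} we can also arrange that $L(E/H,\varrho,1)\neq0$.
\end{lemma}

\begin{proof}
Since $E$ has no complex multiplication, the automorphic induction of $\pi_K\otimes\chi_3$ is cuspidal. Radziwi\l\l\ and Yang \cite[Theorem 1]{RY} prove that every unitary cuspidal representation of $\mathrm{GL}_4(\A_\Q)$ has Dirichlet twists with non-zero central value, of either parity and with conductor prime to a given integer. This gives a character $\varrho_1$, of sign $w_\infty$ and conductor prime to $N$, with $L(E/K,\chi_3\varrho_1,1)\ne0$.

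Let $r$ be a large prime of good ordinary reduction. The cyclotomic $r$-adic $L$-function of $\pi_K\otimes\chi_3\varrho_1$ \cite{Ma} is a bounded measure which does not vanish at the trivial character. Hence $L(E/K,\chi_3\varrho_1\varrho_2,1)\neq0$ for almost all finite order characters $\varrho_2$ of the cyclotomic $\Z_r$-extension. By Rohrlich \cite{Ro}, the same holds for $L(E,\varrho_1\varrho_2,1)$ and $L(E,\chi_K\varrho_1\varrho_2,1)$. Take $\varrho=\varrho_1\varrho_2$ with $\varrho_2$ of large order. The first assertion alone needs only Rohrlich's theorem.
\end{proof}

Fix such a $\varrho$. Then $\mathbf L(\varrho)$ is a unit of $R_F$ for each of our fields. Write $S(\nu)=\{\fp\mid p:\nu_\fp=1\}$ for the set of exceptional primes of $\nu$. The discussion above proves the following.

\begin{propo}\label{Lp}
Let $\nu$ be a finite order character of $F$ of sign $w_\infty$, unramified at $N_0$. There is a unique $\sL_F(\nu)\in R_F$ with
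\[ \sL_F(\nu)(x)=\Lambda(x,\nu)/\Lambda(x,\varrho) \]
at arithmetic points. Its value at $x_0$ is algebraic. This value is non-zero if and only if $S(\nu)=\emptyset$ and $L(E/F,\nu,1)\neq0$.
\end{propo}

We shall also need non-vanishing quadratic twists. If $\omega$ is a quadratic character of $F$ unramified at $N_0$, the root number of $L(E/F,\omega,s)$ is
\begin{equation}\label{root}
w_F\cdot\omega_\infty(-1)\cdot\omega(N_0\cO_F)\cdot(-1)^{|S(\omega)|},
\end{equation}
with $w_F$ independent of $\omega$. Suppose that the components of $\omega$ above $N\infty$ are prescribed so that this sign is $+1$. By Friedberg and Hoffstein \cite[Theorem B]{FH}, some $\omega$ with these components has $L(E/F,\omega,1)\ne0$.

\subsection{Theta elements}\label{sec-theta}

We consider two cases in parallel. In both, $G=B^\times/F^\times$ for a quaternion algebra $B$ split at $p$, and $U^p$ is the standard subgroup of level $N_0$.
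\begin{itemize}
\item \emph{Definite case.} The algebra $B$ is totally definite. If $d$ is even, it is unramified at all finite places. If $d$ is odd, it is ramified at a single finite place $\fq$, which divides $q_0$. Let $\cC$ be the module of continuous $\I_F$-valued functions on $G(F)\backslash G(\A_{F,f})/U^p$.
\item \emph{Modular case.} Here $F=\Q$ and $B=M_2(\Q)$. Let $\cC$ be the module of continuous functions $\varphi$ from $G(\A_f)/U^p$ to $\Hom(\mathrm{Div}^0\mathbb P^1(\Q),\I_\Q)$ such that $\varphi(\gamma g)=\pm\gamma\varphi(g)$ for $\gamma\in G(\Q)$. The sign is $1$ if $\det\gamma>0$ and $w_\infty$ otherwise.
\end{itemize}
The Hida family gives a continuous $G(F_p)$-equivariant linear map
\[ \Phi:I(\delta)\longrightarrow\cC \]
on which the Hecke operators away from $N$ act by the $a_v$, and the Atkin--Lehner involutions at $N_0$ act by signs. This is the measure-valued form of \cite{BD1} and \cite{BD2}. We take its specialization $\Phi_0$ at $x_0$ to be non-zero, and rational on locally constant $\Q$-valued functions. The map $\Phi_0$ kills every function which is constant in the variable at some $\fp$.

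An \emph{admissible pair} $(M,\nu)$ consists of a quadratic extension $M\subset B$ of $F$ and a finite order automorphic character $\nu$ of the torus $T=M^\times/F^\times$, subject to the following conditions.
\begin{itemize}
\item No prime above $p$ splits in $M$.
\item The primes above $N_0$ split in $M$, except that $\fq$ is inert when it occurs. The character $\nu$ is unramified at all of them.
\item In the modular case, $M$ is real and $\nu$ has sign $w_\infty$.
\end{itemize}

Choose $g\in G(\A_{F,f}^p)$ as follows. For $v\nmid N$, the maximal order $g_vM_2(\cO_v)g_v^{-1}$ meets $M_v$ in the order whose conductor is that of $\nu_v$. For split $v\mid N_0$, the torus $g_v^{-1}T_vg_v$ is diagonal. Put $V=T(F_p)\cdot(T(\A^p_{F,f})\cap gU^pg^{-1})$.

If $T(F_p)$ acts on $\varphi\in\cC$ by $\nu_p^{-1}$, we define, in the two cases respectively,
\[ \mathcal P_\nu(\varphi)=\frac1{|T(F)\cap V|}\sum_t\nu(t)\varphi(tg),\qquad \mathcal P_\nu(\varphi)=\sum_t\nu(t)\varphi(tg)\{r,\varepsilon r\}. \]
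The first sum is over $T(F)\backslash T(\A_{F,f})/V$. The second is over $T(\Q)^+\backslash T(\A_f)/V$, where $+$ denotes positive norm. There $\varepsilon$ generates $T(\Q)^+\cap V$, and $r\in\mathbb P^1(\Q)$ is arbitrary.

Identify $F_p^2$ with $M_p$ as an $M_p$-module. Then $\det(z,z')=\Tr_{M/F}(z\bar z'/\beta)$ for some $\beta\in M_p^\times$ of trace zero. The torus acts by $\nu_p^{-1}$ on the vector $\phi_\nu(z)=\delta(\Nm z)\nu_p(z)^{-1}$. Define
\[ \theta_\nu=\mathcal P_\nu(\Phi(\phi_\nu))\in\I_F[1/p]. \]
In the modular case $\theta_\nu$ is integral.

\begin{propo}\label{wald}
For each arithmetic point $x$ there is a constant $C_x$, independent of the admissible pair, such that
\[ \theta_\nu(x)\,\theta_{\nu^{-1}}(x)=C_x\cdot\delta_x(\Nm\beta)\cdot\Lambda(x,\Ind\nu). \]
Moreover, if $\nu_\fp\ne1$ for all $\fp\mid p$, then $\theta_\nu(x_0)\neq0$ if and only if $L(E/M,\nu,1)\neq0$.
\end{propo}

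\begin{proof}
Put $\rho=\Ind\nu$, and let $\chi_M$ be the quadratic character of $M/F$. Give $T(F_v)$ the measure $L(1,\chi_{M,v})$ times the quotient of $dz/|z|_M$ by $dt/|t|_F$, with self-dual additive measures. Up to a fixed archimedean constant, $\vol(V)\theta_\nu(x)$ is the toric period of a pure tensor $\varphi$ in the representation of $G$ attached to $x$. Let $\varphi'$ be the corresponding vector for $\nu^{-1}$. Waldspurger's formula (\cite{Wa}, see also \cite[Section 2]{CST}) gives
\[ \theta_\nu(x)\theta_{\nu^{-1}}(x)=c(x)\,L(\tfrac12,\pi_x\otimes\rho)\prod_v\frac{\alpha_v}{\vol(V_v)^2}, \]
where
\[ \alpha_v=c_v(x)\frac{L(1,\chi_{M,v})}{L(\frac12,\pi_{x,v}\otimes\rho_v)}\int_{T(F_v)}\langle t\varphi_v,\varphi'_v\rangle\nu_v(t)\,dt. \]
The constants $c(x)$ and $c_v(x)$ do not depend on the pair.

At the archimedean places and at $\fq$, the local data are independent of the pair up to conjugation. At a split $v\mid N_0$, the integral is a product of two zeta integrals of the new vector, so $\alpha_v$ is again independent of the pair. At $v\nmid N$ the vectors are spherical. There $\alpha_v/\vol(V_v)^2$ is $\Nm\mathfrak f(\rho_v)^{1/2}$ times a constant depending only on $F_v$ \cite[Section 3]{CST}.

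Now let $v=\fp$ divide $p$. An invariant pairing on $\pi_{x,\fp}$ is
\[ \langle\phi,\phi'\rangle=\int_{F_\fp^\times\backslash(F_\fp^2\setminus0)}\widehat\phi\,\phi',\qquad \widehat\phi(z')=\int_{F_\fp^2}\phi(z)\,\mathbf e(\det(z,z'))\,dz. \]
The Fourier transform is that of a homogeneous distribution; it is the standard intertwining operator. The vector $\phi_\nu$ is the ramified character $\mu=(\delta_x\circ\Nm)\nu^{-1}$ of $M_\fp^\times$. The standard measure on $F_\fp^2$ is $|\beta|_M^{-1/2}$ times the self-dual measure on $M_\fp$. Tate's local functional equation therefore gives
\[ \widehat\phi_\nu(z')=|\beta|_M^{1/2}\,\epsilon(0,\mu^{-1})\,\mu(\beta/\bar z')\,|z'|_M^{-1}. \]
Since $\phi_{\nu^{-1}}(z')=\mu(\bar z')$, we find that, up to a constant depending only on $F_\fp$,
\[ \langle\phi_\nu,\phi_{\nu^{-1}}\rangle=\mu(\beta)\,\epsilon(0,\mu^{-1})\,\vol(T(F_\fp))/L(1,\chi_{M,\fp}). \]
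The Euler factor at $\fp$ is $1$, and $V_\fp=T(F_\fp)$. So the contribution of $\fp$ is $\mu(\beta)\epsilon(0,\mu^{-1})$, times a constant independent of the pair. By Fr\"ohlich and Queyrut \cite{FQ}, $\nu_\fp(\beta)=\epsilon(\frac12,\nu_\fp)$. Inductivity in degree zero now gives
\[ \mu(\beta)\epsilon(0,\mu^{-1})=\delta_x(\Nm\beta)\,\frac{\epsilon(0,\delta_x^{-1}\otimes\rho_\fp)}{\epsilon(\frac12,\rho_\fp)}. \]
As $\rho$ is self-dual, the first assertion follows.

For the second assertion we apply Waldspurger's formula at $x_0$. The local integrals away from $p$ are non-zero. If $\nu_\fp\neq1$, then $\phi_\nu$ and $\phi_{\nu^{-1}}$ span two dual eigenlines of the compact torus in the Steinberg representation. So the integral at $\fp$ is also non-zero.
\end{proof}

\begin{coro}\label{geodesic}
In the modular case with $M=K$, there is a unit $\mathbf c\in R_\Q^\times$, algebraic at $x_0$ and independent of $\nu$, such that
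\[ \theta_\nu\,\theta_{\nu^{-1}}=\mathbf c\cdot\sL_K(\nu)|_\Q. \]
\end{coro}

\begin{proof}
Choose quadratic Dirichlet characters $\omega,\omega'$ of sign $w_\infty$ which are unramified and equal at the primes dividing $N_0$, and whose components at $p$ are the two ramified quadratic characters. By \eqref{root}, a suitable common value at $q_0$ makes both root numbers $+1$. So we may assume that $L(E,\omega,1)L(E,\omega',1)\neq0$.

The field cut out by $\omega\omega'$, with the character $\omega$, is an admissible pair. Its theta element $\theta_0$ is a unit of $R_\Q$, and is rational at $x_0$. Let $\beta_0$ be its element $\beta$. By Proposition \ref{wald} and \eqref{artin}, the corollary holds with
\[ \mathbf c=\theta_0^2\,\delta(\Nm\beta/\Nm\beta_0)\,\frac{\sL_\Q(\varrho\chi_K)}{\sL_\Q(\omega)\sL_\Q(\omega')}.\qedhere \]
\end{proof}

\section{Derivatives of theta elements}

\subsection{Indefinite integrals}

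Let $(M,\nu)$ be admissible, and let $\fp\mid p$ be inert in $M$, with $\nu_\fp=1$. In this subsection the components at the other primes above $p$ are always those of $\phi_\nu$, and we omit them from the notation.

Let $\mathcal H$ be the set of $F_\fp$-linear isomorphisms $\tau:F_\fp^2\to M_\fp$, modulo $M_\fp^\times$. This is the set of $M_\fp$-points of the $\fp$-adic upper half plane. The identification chosen above is a point $\tau_0\in\mathcal H$ fixed by the torus.

Let $\lambda:M_\fp^\times\to k$ be a continuous homomorphism. A \emph{$\lambda$-primitive} is a $G(F_\fp)$-equivariant map $\tau\mapsto\Phi^\lambda(\tau)$, from $\mathcal H$ to the $k$-valued forms with the Hecke eigenvalues of $E$, such that
\[ \Phi^\lambda(\tau)-\Phi^\lambda(\tau')=\Phi_0\big(\lambda\circ(\tau/\tau')\big). \]
There is at most one. Indeed, the difference of two of them is a $G(F_\fp)$-invariant eigenform, and $\pi_F$ is ramified at $\fp$.

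\begin{lemma}\label{derivative}
Let $\lambda\in\Hom_{\rm cts}(E(F_\fp),k)$, regarded as a tangent vector of $R_F$. Then the $(\lambda\circ\Nm)$-primitive exists, $\theta_\nu(x_0)=0$, and the derivative of $\theta_\nu$ along $\lambda$ is $\mathcal P_\nu(\Phi^{\lambda\circ\Nm}(\tau_0))$.
\end{lemma}

\begin{proof}
Specialize $\Phi$ along the tangent vector to $k[X]/(X^2)$. Then $\delta_\fp=1+X\lambda$, and the other components of $\delta$ are trivial. Since $\Phi_0$ kills the constants, we can write
\[ \Phi(\delta\circ\Nm\circ\tau)=X\cdot\Phi'(\tau). \]
Rescaling $\tau$ multiplies the left side by a scalar congruent to $1$ modulo $X$, which has no effect. The same is true of the factor $\delta(\det g)^{-1}$ in the action of $g$. Thus $\Phi'$ is well defined and equivariant. Its Hecke eigenvalues are those of $E$. Finally,
\[ \delta\circ\Nm\circ\tau-\delta\circ\Nm\circ\tau'=X\cdot\lambda\circ\Nm\circ(\tau/\tau'). \]
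So $\Phi'$ is the required primitive. Taking $\tau=\tau_0$ gives the remaining assertions.
\end{proof}

\subsection{Stark--Heegner points}\label{sec-SH}

Consider the modular case with $M=K$. We identify $\Q^2$ with $K$. For $v\nmid N$ we take $g_vM_2(\Z_v)g_v^{-1}$ to be the endomorphism ring of the order of $K_v$ whose conductor is that of $\nu_v$. For $v\mid N_0$ we fix $g_v$ independently of $\nu$.

The $\log^+$-primitive exists by Lemma \ref{derivative}. Since $\log^-$ vanishes on $\Q_p^\times$, the $\log^-$-primitive is
\begin{equation}\label{minus}
\Phi^{\log^-}(\tau)=\Phi_0(\log^-\circ\,\tau).
\end{equation}
Their average $\Phi^{\log}$ has values in $K_p$. The Stark--Heegner point $P_t\in E(K_p)\otimes\Q$ is defined by
\[ \log P_t=\Phi^{\log}(\tau_0)(tg)\{r,\varepsilon r\}, \]
and $P_\chi=\sum_t\chi(t)P_t$. Thus $\lambda(P_\chi)=\mathcal P_\chi(\Phi^\lambda(\tau_0))$ for every $\lambda=u\log^++v\log^-$.

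This is the adelic form of the definition in \cite{Da}, up to a non-zero rational factor. Indeed, the logarithm of Darmon's indefinite integral satisfies the same difference relation, and it is invariant under his $p$-arithmetic group $\Gamma$. Two such functions differ by a $\Gamma$-invariant modular symbol. Such a symbol vanishes on $\{r,\gamma r\}$ for $\gamma\in\Gamma$, because $\Gamma$ has finite abelianization.

\begin{lemma}\label{reflection}
There are a sign $w$ and an element $t_0\in\prod_{v\mid N_0}T(\Q_v)$, independent of $\nu$ and $\chi$, such that
\[ \theta_{\nu^{-1}}=w\,\nu(t_0)\,\theta_\nu,\qquad \log^\pm P_{\chi^{-1}}=\pm w\,\chi(t_0)\log^\pm P_\chi. \]
\end{lemma}

\begin{proof}
Let $j\in G(\Q)$ be the conjugation of $K=\Q^2$. It inverts $T$. At $v\nmid N$ it preserves the chosen order. At $v\mid N_0$, the matrix $g_v^{-1}jg_v$ is a diagonal matrix times the Atkin--Lehner matrix. At $p$ it sends $\phi_\nu$ to $\phi_{\nu^{-1}}$, and $\tau_0$ to $\bar\tau_0$. By uniqueness of primitives, $\Phi^{\log^\pm}(\bar\tau)=\pm\Phi^{\log^\pm}(\tau)$. Apply the left equivariance under $j$ to each term of the sum defining $\mathcal P_\nu$, and change variables in $t$. Both formulas follow.
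\end{proof}

\subsection{Heegner points}

Call a quadratic character $\omega$ of $F$ \emph{good} if it has sign $w_\infty$, is unramified at $N$, and $L(E/F,\omega,s)$ has root number $(-1)^{|S(\omega)|}$. A \emph{companion} of $\omega$ is a quadratic character $\omega_0$ which agrees with $\omega$ above $N_0\infty$, is ramified at every $\fp\mid p$, and satisfies $L(E/F,\omega_0,1)\neq0$.

By \eqref{root}, every good character has a companion. By Proposition \ref{Lp}, $\sL_F(\omega_0)\doteq1$. Write $F_\omega$ for the field cut out by $\omega$. Part (c) below is a variant of the formulas of \cite{BD1} and \cite{Mo1}.

\begin{propo}\label{square}
Let $\omega$ be good, with companion $\omega_0$. There is an element $\theta\in\prod_{\fp\in S(\omega)}W_\fp$ with the following properties.
\begin{enumerate}
\item[(a)] $\sL_F(\omega)/\sL_F(\omega_0)=(1+O(1))\,\theta^2$.
\item[(b)] $\theta(x_0)\in\Q$.
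\item[(c)] Suppose that $d$ is odd and $S(\omega)=\{\fp\}$. Then the linear term of $\theta$ is $\lambda_\fp(y)$, for a point $y\in(E(F_\omega)\otimes\Q)^\omega$. This point is non-zero if and only if $L'(E/F,\omega,1)\ne0$.
\end{enumerate}
\end{propo}

\begin{proof}
We choose a third quadratic character $\omega_1$ with the following local components.
\begin{itemize}
\item It has sign $-w_\infty$.
\item It agrees with $\omega$ above $N_0$, except that for odd $d$ it is the other unramified quadratic character at $\fq$.
\item At $\fp\in S(\omega)$ it is unramified and non-trivial. At the other primes above $p$ it is the ramified quadratic character different from $\omega_{0,\fp}$.
\end{itemize}
Its root number is $+1$ by \eqref{root}, so we may assume that $L(E/F,\omega_1,1)\neq0$.

Put $M=F_{\omega\omega_1}$, and let $\nu$ be the restriction of $\omega$ to $M$. Define $(M_0,\nu_0)$ in the same way from $\omega_0$. Both pairs are admissible in the definite case, with $\Ind\nu=\omega\oplus\omega_1$ and $\Ind\nu_0=\omega_0\oplus\omega_1$. The character $\nu_\fp$ is trivial exactly when $\fp\in S(\omega)$, while no $\nu_{0,\fp}$ is trivial. By Proposition \ref{wald}, $\theta_{\nu_0}(x_0)\in\Q^\times$, and $\theta=\theta_\nu/\theta_{\nu_0}$ satisfies (a) and (b).

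Let $\fp\in S(\omega)$. Modulo $W_\fp$, the vector $\phi_\nu$ is constant at $\fp$ by Lemma \ref{tangent}, so $\Phi(\phi_\nu)$ is $G(F_\fp)$-invariant. By strong approximation it factors through the reduced norm. It is therefore killed by $a_v^2-(\Nm v+1)^2$, which is a unit of $R_F$. Hence $\theta\in W_\fp$. The intersection of these ideals is their product.

We turn to (c). Consider the tower of Shimura curves attached to the incoherent quaternion algebra ramified at $\fp$, $\fq$ and all real places. Divide it by the centre and by the local group at $\fp$. Since $E$ has split multiplicative reduction at $\fp$, it is parametrized by this quotient. By the theorem of \v Cerednik and Drinfeld, the quotient is uniformized by $G(F)$ acting on the product of the $\fp$-adic upper half plane with $G(\A_{F,f}^\fp)$. The points $[\tau_0,tg]$ are CM points for $M$.

We use the Manin--Drinfeld uniformization of the Jacobian, as in \cite{BD1} and \cite{Mo1}. It attaches to the rational harmonic cocycle $\Phi_0$ a map $f$ from the curve to $E$, with rational coefficients, which kills the Hodge class. The difference $f[\tau,h]-f[\tau',h]$ is the image under Tate's uniformization of the multiplicative integral of $\tau/\tau'$ against this cocycle. Therefore $\lambda_\fp\circ\Tr_{M_\fp/F_\fp}\circ f$ is the $(\lambda_\fp\circ\Nm)$-primitive. By Lemma \ref{derivative}, the linear term of $\theta_\nu$ is a non-zero rational multiple of
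\[ \lambda_\fp(\Tr_{M_\fp/F_\fp}y_\nu),\qquad y_\nu=\sum_t\nu(t)f[\tau_0,tg]. \]

The Heegner point $y_\nu$ lies in $(E(F_\omega)\otimes\Q)^\omega\oplus(E(F_{\omega_1})\otimes\Q)^{\omega_1}$. The second summand vanishes by the theorem of Kolyvagin--Logachev and Zhang \cite[Theorem A]{Zh}, since $L(E/F,\omega_1,1)\neq0$. As $\omega_\fp=1$, the trace is then $2y_\nu$.

The local toric integrals of our test vector are non-zero. Away from $\fp$ this was seen in the proof of Proposition \ref{wald}, and at $\fp$ both the representation and the character are trivial. By the Gross--Zagier formula of Yuan, Zhang and Zhang \cite[Theorem 1.2]{YZZ}, $y_\nu$ is non-zero if and only if $L'(E/F,\omega,1)L(E/F,\omega_1,1)\neq0$.
\end{proof}

\section{An exceptional zero formula}

In this section we prove Theorem \ref{hessian}. We take coordinates $(u,v)$ on the completion of $R_K$ such that
\[ \delta(z)=\exp(u\log^+z+v\log^-z)\qquad\text{for units } z \text{ of } K_p. \]
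The family over $\Q$ is the line $v=0$. The conjugation of $K$ acts on $R_K$ by $v\mapsto-v$. We abbreviate
\[ a=\log^+P_\chi,\quad b=\log^-P_\chi,\quad a'=\log^+P_{\chi^{-1}},\quad b'=\log^-P_{\chi^{-1}}. \]

\subsection{Auxiliary characters}

Let $T=K^\times/\Q^\times$.

\begin{lemma}\label{aux}
There are a non-zero multiple $\eta:T(\Q_p)\to\Z_p$ of $\log^-$, primes $\ell_n=\fl_n\bar\fl_n$ split in $K$, and homomorphisms $\xi_n:T(\Q)\backslash T(\A)\to\Z/p^n\Z$ with the following properties.
\begin{enumerate}
\item[(a)] $\xi_n$ is unramified outside $p\ell_n$, and its component at $p$ is $\eta$ modulo $p^n$.
\item[(b)] The numbers $a_{\ell_n}(E)-\chi(\fl_n)-\chi(\fl_n)^{-1}$ converge to some $e\in k^\times$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $V_0$ be the image in $T(\A_f)$ of the unit ideles, and let the unit $\varepsilon$ generate $T(\Q)^+\cap V_0$. It is not a $p$-th power in $K$. The extension $K(\varepsilon^{1/p})/K$ is not Galois, so $\varepsilon$ is not a $p$-th power in $K(\mu_{p^\infty})$ either.

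The automorphisms of $\bar\Q$ over $K(\mu_{p^\infty})$ which move $\varepsilon^{1/p}$ thus form a non-empty open set. By Serre's open image theorem, their traces on the Tate module of $E$ take infinitely many values. Choose one of them, $\gamma$, such that $e=\Tr\gamma-\chi(\gamma)-\chi(\gamma)^{-1}$ is non-zero. Let $\ell_n$ be a large prime with Frobenius $\gamma$ in $H_\chi(\mu_{p^n},\varepsilon^{1/p},E[p^n])$. Then (b) holds.

We have $\ell_n\equiv1\pmod{p^n}$, and the image of $\varepsilon$ in the quotient $\mathbb F_{\ell_n}^\times$ of $T(\Z_{\ell_n})$ is not a $p$-th power. Let $\eta_0$ be a non-zero $\Z_p$-valued multiple of $\log^-$. There is then a homomorphism $\eta_n:T(\Z_{\ell_n})\to\Z/p^n\Z$ with $\eta_n(\varepsilon)=-\eta_0(\varepsilon)$. So $\eta_0+\eta_n$ is defined on $V_0/\varepsilon^\Z$.

This group has finite index $h$ in $T(\Q)^+\backslash T(\A_f)$, where $h$ is the narrow class number of $K$. Put $\xi_n(t)=(\eta_0+\eta_n)(t^h)$ and $\eta=h\eta_0$. As $\xi_n$ has odd order, it is trivial on all of $T(\Q)$.
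\end{proof}

Write $\cO[\Z/p^n\Z]=\cO[[Y]]/((1+Y)^{p^n}-1)$, and let $\nu_n=\chi\cdot(1+Y)^{\xi_n}$. For a specialization $\nu$ of $\nu_n$ to a character with values in $\bar\Q_p$, put
\[ \mathcal E(\nu)=\begin{cases}1&\text{if $\nu$ is ramified at $\ell_n$},\\ \prod_{\fl\mid\ell_n}\big(a_\fl-\nu(\fl)-\nu(\fl)^{-1}\big)\in\I_K&\text{otherwise.}\end{cases} \]

We first interpolate the functions $\mathcal E(\nu)\sL_K(\nu)$. Consider $\mathbf L_\fm(\nu_n)$ with $\fm=\ell_n\mathfrak f(\chi)$, and recall the local factors listed in Section \ref{sec-L}. The components of $\nu$ at $\fl_n$ and $\bar\fl_n$ are even and inverse to each other. If they are ramified, their Gauss sums have product $\ell_n$, which is the contribution of $\ell_n$ to $\Nm\mathfrak f(\nu)^{1/2}$. If not, these two places contribute $\mathcal E(\nu)$.

The other Gauss sums depend only on $\chi$, up to the value of $\nu$ at a fixed idele. Also $\epsilon(\frac12,\nu_p^{-1})=1$ by \cite{FQ}, since $\nu_p$ has odd order. Multiply $\mathbf L_\fm(\nu_n)/\mathbf L(\varrho)$ by a suitable power of $1+Y$ and by a constant independent of $n$. We obtain an element $\sL_n\in R_K[\Z/p^n\Z]$ whose specializations are
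\begin{equation}\label{Ln}
\sL_n(\nu)=\mathcal E(\nu)\,\sL_K(\nu).
\end{equation}
The $\sL_n$ have a common denominator in $\I_K$ which does not vanish at $x_0$.

Next, let $\theta_n,\theta_n'\in\I_\Q[\Z/p^n\Z]$ be the theta elements of $\nu_n$ and $\nu_n^{-1}$, formed with the order of conductor $\ell_n$ at $\ell_n$. If $\nu$ is ramified at $\ell_n$, then $\theta_n$ specializes to $\theta_\nu$. Otherwise it specializes to
\begin{equation}\label{norm}
\big(a_{\ell_n}-\nu(\fl_n)-\nu(\fl_n)^{-1}\big)\theta_\nu.
\end{equation}
This is the usual norm relation: the translates of that order by local units are all the sublattices of index $\ell_n$ of the maximal order, other than $\fl_n$ and $\bar\fl_n$. Applying Corollary \ref{geodesic} to every specialization, we get
\begin{equation}\label{finite}
\theta_n\,\theta_n'=\mathbf c\cdot\sL_n|_\Q.
\end{equation}

\subsection{Passage to the limit}

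Lift $\theta_n$, $\theta_n'$ and the numerator of $\sL_n$ to the compact rings $\I_\Q[[Y]]$ and $\I_K[[Y]]$. Pass to a subsequence along which these lifts converge, and along which the factors $\mathcal E(\chi)$ converge. We obtain limits $\theta_\infty$, $\theta'_\infty$ and $\sL_\infty$. Identities which hold for all $n$ pass to the limit, because $(1+Y)^{p^n}-1$ tends to zero and ideals are closed.

Define a coordinate $t$ by $(1+Y)^{\eta}=\exp(t\log^-)$. We regard $\sL_\infty$ as an element of $k[[u,v,t]]$.

\begin{propo}\label{four}
The series $\sL_\infty$ has the following properties.
\begin{enumerate}
\item[(a)] $\sL_\infty(u,v,0)=(e^2+O(1))\,\sL_K(\chi)$.
\item[(b)] $\sL_\infty(u,0,t)=\mathbf c(x_0)\,e^2\,(ua-tb)(ua'+tb')+O(3)$.
\item[(c)] $\sL_\infty(u,-v,t)=\sL_\infty(u,v,t)$.
\item[(d)] $\sL_\infty(0,v,-v)=O(3)$.
\end{enumerate}
\end{propo}

\begin{proof}
(a) This follows from \eqref{Ln} and Lemma \ref{aux}(b).

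(b) By \eqref{norm} and Lemma \ref{derivative}, $\theta_\infty(u,0)=eua+O(2)$. At $x_0$ we have
\[ \phi_{\nu_n}\equiv1-Y\,\eta\circ\tau_0\pmod{(p^n,Y^2)}, \]
and $\Phi_0$ kills the constant $1$. So, modulo this ideal, $\theta_n(x_0)$ is $-Y$ times the $\chi$-period of $\Phi_0(\eta\circ\tau_0)$, formed with conductor $\ell_n$ at $\ell_n$. The norm relation applies to this period as well. By \eqref{minus}, the limit satisfies $\theta_\infty(0,t)=-etb+O(2)$. Hence
\[ \theta_\infty=e(ua-tb)+O(2),\qquad\text{and likewise}\qquad\theta_\infty'=e(ua'+tb')+O(2). \]
Now use \eqref{finite}.

(c) Let $\nu$ be a specialization of $\nu_n$. Let $x$ be an arithmetic point of $\I_K$, with conjugate $\bar x$. Conjugation inverts $\nu$ and fixes $\varrho$ and $\mathcal E(\nu)$. In particular $\Lambda(\bar x,\nu)=\Lambda(x,\nu^{-1})$. By \eqref{Ln}, it is enough to show that $\Lambda(x,\nu^{-1})=\Lambda(x,\nu)$.

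We compute the $\epsilon$-factor in the functional equation of $\pi_x\otimes\nu$. The two real places together contribute $1$. The places above a rational prime not dividing $N$ contribute $\prod_v\epsilon(\frac12,\nu_v)^2$, which is $1$ because $\nu$ is trivial on $\A_\Q^\times$. For the same reason, the places above $N_0$ contribute the product of the Atkin--Lehner signs of $\pi_x$. This product is $1$, since those of $\pi_K$ occur in equal pairs.

The parameter of $\pi_{x,p}$ is $\delta_x|\cdot|^{1/2}\oplus\delta_x^{-1}|\cdot|^{-1/2}$. So the place $p$ contributes
\[ \epsilon(1,\delta_x\nu_p)\,\epsilon(0,\delta_x^{-1}\nu_p)=\frac{\epsilon(0,\delta_x^{-1}\nu_p)}{\epsilon(0,\delta_x^{-1}\nu_p^{-1})}. \]
The functional equation is therefore the required identity.

(d) Work modulo the ideal of $\I_K[[Y]]$ generated by the $\delta(z)(1+Y)^{\eta(z)}-1$ with $z\in\cO_p^\times$. Near the origin, this ideal defines the curve $u=0$, $t=-v$. Modulo it, $\delta\nu_{n,p}$ is trivial on units, so $Z_\fm(1_{\cO_p},\nu_n)$ is defined. This is the improved $p$-adic $L$-function. We have
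\[ 1_{\cO_p^\times}=1_{\cO_p}-\delta(p)^{-1}a(p)1_{\cO_p} \]
and $\nu_{n,p}(p)=1$. By \eqref{Up},
\[ \mathbf L_\fm(\nu_n)\equiv(1-\delta(p)^{-1})\cdot Z_\fm(1_{\cO_p},\nu_n). \]

At $x_0$ and $Y=0$, the second factor is a zeta integral for $\pi_K\otimes\chi$ at the centre. It vanishes, because $L(E/K,\chi,1)=0$. After passing to a further subsequence, we obtain the same factorization for $\sL_\infty$, with a second factor which vanishes at the origin. The first factor vanishes at the origin too. It is invariant under conjugation, hence even in $v$, so it is $O(2)$ on the curve.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hessian}]
Put $c=\mathbf c(x_0)$. By (b) and (c), there is some $\kappa\in k$ with
\[ \sL_\infty=ce^2\big((ua-tb)(ua'+tb')+\kappa v^2\big)+O(3). \]
By (d), $\kappa=bb'$. Then (a) gives
\[ \sL_K(\chi)=c\,(aa'u^2+bb'v^2)+O(3). \]
Lemma \ref{reflection} shows that $ab'+a'b=0$. So the quadratic term is $c(ua+vb)(ua'+vb')$.
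\end{proof}

\section{Characters of order three and six}

We now prove Theorem \ref{main}. We assume (H1) throughout.

\subsection{Factorizations}

Let $\sigma\in\Gal(H_\chi/K)$ have order three. The three primes of $H$ above $p$ correspond to the embeddings $\sigma^i:H\to K_p$, for $i=0,1,2$. The field $F_3$ has a prime $\fp_1$ of degree one, given by $\sigma^0$. It also has a prime $\fp_2$ of degree two, whose completion we identify with $K_p$ through $\sigma$. On $F_3$, the embedding $\sigma^2$ is the conjugate of $\sigma$.

Let $U$ be the plane of logarithms $\lambda=u\log^++v\log^-$, and put $\bar\lambda=u\log^+-v\log^-$. The tangent space of $R_H$ is $U^3$, and $\sigma$ permutes its factors cyclically. The directions coming from $K$ and from $F_3$ are, respectively,
\begin{equation}\label{directions}
(\lambda,\lambda,\lambda)\qquad\text{and}\qquad(u_0\log^+,\lambda,\bar\lambda).
\end{equation}

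We have $\Ind_{F_3}^\Q\psi=\psi\oplus\Ind_K^\Q\chi$, and similarly for $\psi'$. The root numbers of $L(E,\psi,s)$, $L(E,\psi',s)$ and $L(E/K,\chi,s)$ are $+1$, $-1$ and $-1$. This gives the following table, which shows that all five characters are good.
\[
\begin{array}{c|ccccc}
(F,\omega)&(\Q,\psi)&(\Q,\psi')&(F_3,\psi)&(F_3,\psi')&(H,\psi)\\ \hline
S(\omega)&\emptyset&\{p\}&\{\fp_2\}&\{\fp_1,\fp_2\}&\text{all three primes}\\
\text{root number}&+1&-1&-1&+1&-1
\end{array}
\]

By \eqref{artin}, we have
\begin{align}
\sL_K(\psi)|_\Q&\doteq\sL_\Q(\psi)\,\sL_\Q(\psi'),\label{f1}\\
\sL_{F_3}(\psi)|_\Q&\doteq\sL_\Q(\psi)\,\sL_K(\chi)|_\Q,\label{f2}\\
\sL_H(\psi)|_K&\doteq\sL_K(\psi)\,\sL_K(\chi)\,\sL_K(\chi^{-1}),\label{f3}\\
\sL_H(\psi)|_{F_3}&\doteq\sL_{F_3}(\psi)\,\sL_{F_3}(\psi').\label{f4}
\end{align}
The omitted factors are the $p$-adic $L$-functions of $\varrho\chi_K$ and $\varrho\chi_3^{\pm1}$. They are units with algebraic values at $x_0$, by Lemma \ref{varrho} and Proposition \ref{Lp}. By (H1), also $\sL_\Q(\psi)\doteq1$.

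\subsection{The local and the global points}

Compare quadratic terms in \eqref{f1}, using Theorem \ref{hessian} and Proposition \ref{square}(c). By (H1), there is a non-zero point $y'\in(E(\Q_{\psi'})\otimes\Q)^{\psi'}$ such that
\begin{equation}\label{genus}
\log^+P_\psi\in\bar\Q^\times\cdot\log y'.
\end{equation}
In particular $\log^+P_\psi\neq0$. Lemma \ref{reflection} then gives
\begin{equation}\label{sign}
w\,\psi(t_0)=1,\qquad\log^-P_\psi=0.
\end{equation}

Put $\zeta=\chi_3(t_0)$, a cube root of unity, and write
\[ \zeta^{-1}P_\chi=A+\sqrt{-3}\,B,\qquad A,B\in E(K_p)\otimes\Q. \]
Conjugating the coefficients gives $\zeta P_{\chi^{-1}}=A-\sqrt{-3}\,B$. By \eqref{sign} and Lemma \ref{reflection}, we have $\log^\pm(\zeta P_{\chi^{-1}})=\pm\log^\pm(\zeta^{-1}P_\chi)$. Hence $\bar A=A$ and $\bar B=-B$. With $r=\log A$ and $s=\log B$, we get
\begin{equation}\label{rs}
\lambda(P_\chi)\,\lambda(P_{\chi^{-1}})=4\,(r^2u^2+3s^2v^2).
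\end{equation}

Let $\theta$ and $y$ be given by Proposition \ref{square} for $(F_3,\psi)$. By (H1),
\begin{equation}\label{GZ}
y\neq0\iff L'(E/K,\chi,1)\neq0.
\end{equation}
Put $y_i=\sigma^iy\in E(H_\chi)\otimes\Q$. The sum $y_0+y_1+y_2$ lies in $(E(\Q_\psi)\otimes\Q)^\psi$, which is zero by (H1) and Kolyvagin's theorem. So if $y\neq0$, then $y_1\neq y_2$.

Since $\psi(p)=-1$, we have $\bar y_0=-y_0$ and $\bar y_1=-y_2$. The localization of $y$ at $\fp_2$ is $y_1$, up to a sign which plays no role. The linear term of $\theta$ is therefore
\begin{equation}\label{linear}
\lambda(y_1)=u\log(y_1-y_2)-v\log y_0.
\end{equation}
Comparing quadratic terms in \eqref{f2} gives
\begin{equation}\label{plus}
r=\alpha\cdot\log(y_1-y_2)\qquad\text{for some }\alpha\in\bar\Q^\times.
\end{equation}
It remains to determine $s$.

\subsection{The trilinear form}

\begin{propo}\label{key}
If $y=0$, then $r=s=0$. If $y\neq0$, then the linear form \eqref{linear} divides $r^2u^2-s^2v^2$.
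\end{propo}

\begin{proof}
By Proposition \ref{square}, $\sL_H(\psi)\doteq\Theta^2$, where $\Theta$ lies in the product of the three ideals $W_\fp$. The cubic term $\Pi$ of $\Theta$ is therefore a trilinear form on $U^3$.

The interpolation property shows that $\sL_H(\psi)$ is invariant under $\sigma$. Hence $\Pi^2$ is invariant, and so is $\Pi$, because $\sigma$ has order three. The cyclically invariant trilinear forms are the sums of symmetric and alternating ones. As $\dim U=2$, there are no non-zero alternating ones. So $\Pi$ is symmetric.

Now apply Theorem \ref{hessian} to the three factors of \eqref{f3}. By \eqref{genus}, \eqref{sign} and \eqref{rs},
\[ \Pi(\lambda,\lambda,\lambda)=c_1\,u\,(r^2u^2+3s^2v^2),\qquad c_1\neq0. \]
A symmetric form is the polarization of its diagonal. Writing $\lambda_i=u_i\log^++v_i\log^-$, we get
\[ \Pi(\lambda_0,\lambda_1,\lambda_2)=c_1\big(r^2u_0u_1u_2+s^2(u_0v_1v_2+v_0u_1v_2+v_0v_1u_2)\big). \]
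In the directions \eqref{directions} coming from $F_3$, this becomes
\begin{equation}\label{restricted}
\Pi(u_0\log^+,\lambda,\bar\lambda)=c_1\,u_0\,(r^2u^2-s^2v^2).
\end{equation}

On the other hand, let $\theta'\in W_{\fp_1}W_{\fp_2}$ be given by Proposition \ref{square} for $(F_3,\psi')$. By \eqref{f4}, $(\Theta|_{F_3})^2\doteq(\theta\theta')^2$. Here $\theta=O(1)$ and $\theta'=O(2)$. Comparing terms of degree six shows that \eqref{restricted} is a non-zero constant times the product of the linear term of $\theta$ and the quadratic term of $\theta'$. Both assertions follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}{\rm (a)} and {\rm (b)}]
If $y=0$, then $P_\chi=0$ by Proposition \ref{key}. All three parts of the theorem hold in this case, by \eqref{GZ}.

Suppose that $y\neq0$. Then $r\neq0$ by \eqref{plus}, which proves (a). Moreover $\alpha\in\Q_p$, because $A$ and $y_1-y_2$ are fixed by conjugation. By Proposition \ref{key}, the form \eqref{linear} is proportional to $ru+sv$ or to $ru-sv$. Together with \eqref{plus}, this gives $s=\pm\alpha\log y_0$. Hence
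\[ P_\chi=\alpha\,\mathbf P,\qquad\mathbf P=\zeta\big(y_1-y_2\pm\sqrt{-3}\,y_0\big). \]
For $\zeta_3=(-1+\sqrt{-3})/2$, the relation $y_0+y_1+y_2=0$ gives
\[ y_0+\zeta_3^{\pm1}y_1+\zeta_3^{\pm2}y_2=\pm\tfrac{\sqrt{-3}}2\big(y_1-y_2\mp\sqrt{-3}\,y_0\big). \]
So $\mathbf P$ is an eigenvector of $\Gal(H_\chi/K)$ with character $\chi$ or $\chi^{-1}$.
\end{proof}

\subsection{Rationality of the constant}

\begin{proof}[Proof of Theorem \ref{main}{\rm (c)}]
We may assume that $y\neq0$. The character $\omega_0$ of (H2) is a companion of $\psi$ over both $\Q$ and $F_3$. Put $\nu=\chi_3\omega_0$. Then $L(E/K,\nu,1)\neq0$ and $\nu_p\neq1$. By \eqref{artin} and Corollary \ref{geodesic}, we have the exact identity
\begin{equation}\label{exact}
\frac{\sL_{F_3}(\psi)}{\sL_{F_3}(\omega_0)}\Big|_\Q=\frac{\sL_\Q(\psi)}{\sL_\Q(\omega_0)}\cdot\frac{\theta_\chi\,\theta_{\chi^{-1}}}{\theta_\nu\,\theta_{\nu^{-1}}}.
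\end{equation}

We construct $y$ with the companion $\omega_0$. By Proposition \ref{square} and \eqref{linear}, the left side of \eqref{exact} is $u^2\log(y_1-y_2)^2+O(3)$. By the same proposition, the value at $x_0$ of the first factor on the right is the square of a non-zero rational number. By Lemma \ref{derivative} and \eqref{rs}, $\theta_\chi\theta_{\chi^{-1}}=4r^2u^2+O(3)$.

It remains to treat the denominator. The number $\theta_\nu(x_0)$ is a non-zero element of $\Q(\sqrt{-3})$, with conjugate $\theta_{\nu^{-1}}(x_0)$. The characters $\omega_0$ and $\psi$ agree at $N_0$, so \eqref{sign} and Lemma \ref{reflection} give $\theta_{\nu^{-1}}=\zeta\theta_\nu$. Therefore $\zeta^{-1}\theta_\nu(x_0)$ is rational, and its square is $\theta_\nu(x_0)\theta_{\nu^{-1}}(x_0)$.

Comparing coefficients of $u^2$ in \eqref{exact}, we conclude that $\alpha^2$ is the square of a rational number.
\end{proof}

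\begin{remark}\label{rem-H2}
By Proposition \ref{wald}, the condition $L(E/K,\chi_3\omega_0,1)\neq0$ is the non-vanishing of the finite sum of modular symbols $\theta_{\chi_3\omega_0}(x_0)$. Scale $\Phi_0$ to take integer values, and suppose that $\chi_3$ is unramified. This sum is then congruent modulo $\sqrt{-3}$ to the integer $\theta_{\omega_0}(x_0)$. So if this integer is prime to $3$ for one $\omega_0$, then (H2) holds for all unramified cubic characters of $K$ at once.
\end{remark}

\section{Applications to the elliptic Stark conjecture}\label{sec-app}

Let $f$ be the newform of $E$, and let $\mathbf f$ be its Hida family. Let $g$ and $h$ be weight one theta series of $K$, of level prime to $N$ and with inverse nebentypus characters. Then
\[ V_{gh}=V_g\otimes V_h=\Ind\chi_1\oplus\Ind\chi_2 \]
for two ring class characters $\chi_1,\chi_2$ of opposite signs. Choose $p$-stabilizations with $\alpha_g\alpha_h=1$.

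We place ourselves under the standing assumptions of \cite{BSV}. By \cite[Section 3]{BSV}, the square of the triple product $p$-adic $L$-function $\sL_p^f(\mathbf f,g_\alpha,h_\alpha)$ is the product of the Bertolini--Darmon $p$-adic $L$-functions of $\chi_1$ and $\chi_2$, times a unit which is algebraic in weight two. With the derivative formula of \cite{BD2}, this gives
\begin{equation}\label{bsv}
\frac{d^2}{dx^2}\sL_p^f(\mathbf f_x,g_\alpha,h_\alpha)\Big|_{x=x_0}=\log^+P_{\chi_1}\cdot\log^+P_{\chi_2}\pmod{\bar\Q^\times}.
\end{equation}
Note that (H1) also makes sense when $\chi=\psi$ is quadratic.

\begin{coro}
Suppose that $\chi_1$ and $\chi_2$ have order dividing six and satisfy {\rm (H1)}, and that $L(E,V_{gh},s)$ has a zero of order exactly two at $s=1$. Then $(E(\bar\Q)\otimes V_{gh}^\vee)^{G_\Q}$ has dimension two. For any basis $\{P,Q\}$ of this space,
\[ \frac{d^2}{dx^2}\sL_p^f(\mathbf f_x,g_\alpha,h_\alpha)\Big|_{x=x_0}=\log P_{\beta\beta}\cdot\log Q_{\alpha\alpha}-\log Q_{\beta\beta}\cdot\log P_{\alpha\alpha}\pmod{\bar\Q^\times}, \]
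and both sides are non-zero. Here the subscripts denote components along a Frobenius eigenbasis, as in \cite{Ri}. Thus the formula of \cite[Conjecture 1.2]{Ri} holds up to a non-zero algebraic factor.
\end{coro}

\begin{proof}
Each $L(E/K,\chi_i,s)$ has a simple zero. If $\chi_i$ is not quadratic, then $L(E/F_3,\psi,s)$ has a simple zero for the corresponding $F_3$ and $\psi$. By \cite[Theorem A]{Zh}, over $F_3$ and over $\Q$, the space $(E(\bar\Q)\otimes\Ind\chi_i)^{G_\Q}$ is a line. For quadratic $\chi_i$ this follows from (H1) and the theorem of Gross, Zagier and Kolyvagin.

The right side of the formula is the determinant of the logarithms of $P$ and $Q$ on the Frobenius-fixed plane of $V_{gh}^\vee$. In bases adapted to the two summands, the matrix is diagonal. Up to $\bar\Q^\times$, its $i$-th entry is the logarithm of a non-zero Frobenius-fixed point in the $\Ind\chi_i$-isotypic part of the Mordell--Weil group. We may take this point to be $y_1-y_2$, or $y'$ in the quadratic case. By \eqref{plus} and \eqref{genus}, the entry is $\log^+P_{\chi_i}$ modulo $\bar\Q^\times$. Now apply \eqref{bsv}.
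\end{proof}

The method stops at these orders for a concrete reason. If $\chi$ has order five or at least seven, then $\Ind\chi$ has several Galois conjugates, all with root number $-1$. They occur together in the $L$-function over the field playing the role of $F_3$, so the Heegner point over that field is torsion. There is, however, one more cubic case in which a global point is available.

\begin{question}
Does Theorem \ref{main} remain true when the roles of $\psi$ and $\psi'$ in (H1) are exchanged? Theorem \ref{hessian} still applies there, but the central values vanish identically on the Hida family over $F_3$.
\end{question}

\end{document}
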